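\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\usub}{\underline{u}}
\newcommand{\usup}{\overline{u}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Monotone solutions which are not minimizers]{Monotone solutions to bistable diffusion equations which are not global minimizers}
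\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study entire solutions of $-\Delta u=f(u)$, with $f$ of bistable type, which are increasing in one direction. By a theorem of Alberti, Ambrosio, and Cabr\'e, such a solution is a global minimizer of the energy provided that its limits in that direction are $\pm1$.

We prove that this hypothesis cannot be removed. In every sufficiently high dimension, the Allen-Cahn equation has a monotone solution which is not a global minimizer. It also has a monotone global minimizer whose two limits are nonconstant. Both results hold for every smooth double-well potential with nondegenerate wells of equal depth.

Thus, in high dimensions, the monotonicity assumed in the conjecture of De Giorgi implies neither minimality nor the condition on limits under which Savin proved the conjecture.
\end{abstract}

\maketitle

\section{Introduction and main results}

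The subject of this article is the bistable diffusion equation
\begin{equation}\label{eq}
-\Delta u=f(u)\quad\text{in }\R^N
\end{equation}
and its \emph{monotone solutions}, that is, its bounded solutions with $\partial_{x_N}u>0$. The model case is the Allen-Cahn equation, $f(u)=u-u^3$. The associated energy is
$$
\cE(u,D)=\int_D\Big\{\frac12|\nabla u|^2+G(u)\Big\}dx,\qquad G'=-f,
$$
and $u$ is a \emph{global minimizer} if no compactly supported perturbation lowers it.

In 1978 De Giorgi \cite{DG} conjectured that monotone solutions of the Allen-Cahn equation are one-dimensional if $N\le 8$. This was proved by Ghoussoub and Gui \cite{GG} for $N=2$ and by Ambrosio and Cabr\'e \cite{AC} for $N=3$. Savin \cite{S} proved it for $N\le8$ under the additional condition
\begin{equation}\label{limits}
\lim_{x_N\to\pm\infty}u(\cdot,x_N)=\pm1\quad\text{pointwise in }\R^{N-1}.
\end{equation}
For $N\ge9$, del Pino, Kowalczyk, and Wei \cite{dPKW} found monotone solutions which satisfy \eqref{limits} and are not one-dimensional. Condition \eqref{limits} is important because of the following result, which gives access to the variational theory.

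\begin{theorem}[\textbf{Alberti-Ambrosio-Cabr\'e \cite{AAC}}]\label{aac}
Every monotone solution of the Allen-Cahn equation which satisfies \eqref{limits} is a global minimizer.
\end{theorem}

In their study of saddle-shaped solutions, Cabr\'e and Terra \cite{CT} put forward two problems. The first is whether \eqref{limits} can be dispensed with for $N\le8$. The second is whether nonflat global minimizers exist in $\R^8$, and whether the saddle solution is one. The second problem has been solved: Liu, Wang, and Wei \cite{LWW} constructed such minimizers, and Lee and Sarnataro \cite{LS} recently proved the minimality of the saddle solution in all even dimensions $N\ge8$. Regarding the first, \eqref{limits} has been removed for $N=4$ in \cite{CFFFS,LLWWWW}, and for $N\le8$ under the natural energy growth bound (see \cite{LLWWWW2,F2}). A proof of the full conjecture is announced in \cite{OAI}.

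These works remove \eqref{limits} by showing that stable solutions in $\R^{N-1}$ are one-dimensional, which is false for $N\ge9$. They therefore leave open two questions about what monotonicity by itself implies.

\medskip
\noindent\textbf{Question 1.} Is every monotone solution a global minimizer?

\medskip
\noindent\textbf{Question 2.} Does every monotone solution, or at least every monotone global minimizer, satisfy \eqref{limits}?

\medskip

Both answers are affirmative in the dimensions where the conjecture of De Giorgi holds and, to our knowledge, for all the monotone solutions constructed so far. Question 1 is the counterpart of the fact that entire minimal graphs minimize area in every dimension. Without \eqref{limits}, the calibration of \cite{AAC} gives minimality only among competitors lying between the two limits of $u$. For a discussion of Question 2 in $\R^9$, see Section 2 of \cite{F1}.

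We show that both answers are negative. We assume throughout that
\begin{equation}\label{H}
\left\{\begin{array}{l}
G\in C^\infty(\R)\text{ and }G\ge0=G(\pm1)\text{ in }\R,\\
G>0\text{ in }(-1,1)\text{ and }G''(\pm1)>0.
\end{array}\right.
\end{equation}
We write $N=n+1$ and denote points by $(x,t)\in\R^n\times\R$. Our main result is the following.

\begin{theorem}\label{main}
There is an integer $n_0$ such that, for every $n\ge n_0$ and every $G$ satisfying \eqref{H}, the equation $-\Delta U=f(U)$ has a solution $U:\R^{n+1}\to(-1,1)$ which satisfies $\partial_tU>0$ in $\R^{n+1}$ and is not a global minimizer.
\end{theorem}

The same construction shows that the converse of Theorem \ref{aac} fails too.

\begin{theorem}\label{second}
For every $n\ge n_0$ and every $G$ satisfying \eqref{H}, there is a global minimizer $U:\R^{n+1}\to(-1,1)$ with $\partial_tU>0$ whose limits
$$
\usub=\lim_{t\to-\infty}U(\cdot,t)\qquad\text{and}\qquad\usup=\lim_{t\to+\infty}U(\cdot,t)
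$$
are both nonconstant. Moreover, $\usup-\usub\in H^1(\R^n)$ and $\partial_tU\in L^2(\R^{n+1})$.
\end{theorem}

The solution of Theorem \ref{main} has these integrability properties as well. The integer $n_0$ comes from a compactness argument and we do not estimate it. In particular, we leave both questions open in $\R^9$.

Let us describe the proof. The solution $U$ is a heteroclinic connection between two ordered local minimizers $\usub<\usup$ in $\R^n$ which have the same renormalized energy. The difficulty is to find such a pair, that is, a jump in a family of minimizers with prescribed behavior at infinity. This possibility is discussed in \cite{LS}, where it is ruled out at the saddle solution. We force it to occur near a cone different from the Simons cone.

When $n$ is large, a minimal hypersurface of $\R^n$ which is rotationally symmetric in all but a few variables behaves as a mean curvature flow in the remaining ones, with $-|x|^2$ as time. We start from a self-similarly shrinking doughnut in $\R^5$, and arrange that it collapses at $|x|=1$ rather than at the origin. If the doughnut is slightly thickened, its hole closes before it disappears. If it is slightly thinned, the hole never closes. By symmetry, perimeter minimizers are smooth in the region where this happens, and hence they cannot pass continuously from one behavior to the other. This produces a jump, and leads to Theorem \ref{second}.

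To lose minimality we need two jumps which can be tuned independently. We let the thickening depend on one more variable $w$, through a polynomial of degree four with two bumps. Degree four is admissible only if the top eigenvalue of the stability operator of the doughnut is larger than $2$, and this is the reason for working in $\R^5$. The heights of the bumps are two parameters. A degree argument then gives parameters for which the two states of the first bump have equal energy, while the second bump stays in a state which is locally, but not globally, minimizing.

Several of our tools have a history. The view of parabolic equations as high-dimensional limits of elliptic ones is due to Perelman \cite{P} (see also \cite{D}), and it is close here to the elliptic regularization of Ilmanen \cite{I}. Shrinking doughnuts were discovered by Angenent \cite{An}, and Riedler \cite{R} constructed them with the symmetry that we use. We give an existence proof which is stable under perturbation. One-sided perturbations of shrinkers are studied in \cite{BLM,CCMS}. Our geometric barriers are in the spirit of Lawlor \cite{L}. Those for the diffusion equation rely on expansions as in \cite{dPKW,PW}, and they trap minimizers as in \cite{LWW}. The construction of heteroclinic solutions in gaps between minimizers goes back to Bangert \cite{B}.

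Section 2 collects the classical facts that we use. In Section 3 we construct the doughnut and the corresponding minimal cones. In Section 4 we perturb these cones to obtain a two-parameter family of ends, and in Section 5 we locate the perimeter minimizers having such ends. Section 6 contains the barriers for the diffusion equation. Theorems \ref{main} and \ref{second} are proved in Section 7.

\section{Preliminaries}

Truncation at $\pm1$ does not increase the energy. Hence we may modify $G$ outside $[-1,1]$, and we assume that $G''$ is bounded above and below by positive constants there. Bounded entire solutions then satisfy $|u|\le1$. We work with the rescaled equation
\begin{equation}\label{eqeps}
\cN(u):=\eps^2\Delta u+f(u)=0,
\end{equation}
whose energy density is $\frac{\eps^2}2|\nabla u|^2+G(u)$. It suffices to prove the theorems for \eqref{eqeps} with one value of $\eps>0$.

Let $u_0:\R\to(-1,1)$ be the increasing solution of $u_0''+f(u_0)=0$ with limits $\pm1$, translated so that
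\begin{equation}\label{center}
\int_\R z\,u_0'(z)^2\,dz=0.
\end{equation}
Fix $0<\gamma<\min\sqrt{G''(\pm1)}$. Then $u_0'$ and its derivatives are $O(e^{-\gamma|z|})$. If a function $q$ has this decay and is orthogonal to $u_0'$, then $v''+f'(u_0)v=q$ has a unique solution with the same two properties.

The next lemma is the usual variational form of the method of sub and supersolutions; see the proof of Theorem I.2.4 in \cite{St}.

\begin{lemma}\label{obstacle}
Let $v_1\le v_2$ be a smooth subsolution and a smooth supersolution of \eqref{eqeps} in an open set, and let $u\in H^1_{\rm loc}$ satisfy $v_1\le u\le v_2$. Assume that the first variation of the energy at $u$ in the direction $v-u$ is nonnegative whenever $v_1\le v\le v_2$ and $v-u\in H^1$ has compact support. Then $u$ solves \eqref{eqeps}.
\end{lemma}

By a \emph{minimal set} we mean a set $E\subset\R^n$ which minimizes perimeter in every ball. We take $E$ to be the support of its characteristic function, and we write $E'$ for the closure of $\R^n\setminus E$, which is also a minimal set. We use the following facts from \cite{G}. Minimal sets are compact under $L^1_{\rm loc}$ convergence. By the density estimates, this convergence implies local Hausdorff convergence of both $E$ and $E'$. The boundary $\partial E$ is smooth outside a closed set of dimension at most $n-8$.

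\begin{theorem}[\textbf{Modica \cite{M}}]\label{modica}
Let $u_k:\R^n\to[-1,1]$ be global minimizers for \eqref{eqeps} with $\eps=\eps_k\to0$. Then a subsequence converges in $L^1_{\rm loc}$ to $\mathbf 1_E-\mathbf 1_{\R^n\setminus E}$ for some minimal set $E$.
\end{theorem}

We use the maximum principle for minimal sets in the following form.

\begin{lemma}\label{mp}
Let $E$ be a minimal set and $\psi$ a $C^2$ function whose restriction to $E$ has a local maximum at $x$. Then
$$
\Delta\psi(x)-D^2\psi(x)(\nu,\nu)\le0
$$
for some unit vector $\nu$, which is parallel to $\nabla\psi(x)$ if $\nabla\psi(x)\neq0$.
\end{lemma}

\begin{proof}
This is clear if $x$ is interior to $E$, so let $x\in\partial E$. If $\nabla\psi(x)\ne0$, a tangent cone to $E$ at $x$ lies in a half-space and thus is a half-space. Then $x$ is a regular point, and the inequality reads $\Delta_{\partial E}\psi\le0$. If $\nabla\psi(x)=0$, then $q(z)=D^2\psi(x)(z,z)$ is nonpositive on the boundary $C$ of a tangent cone. The first variation formula gives $\int_{C\cap B_1}\Delta_Cq=2\int_{C\cap\partial B_1}q\le0$. We take as $\nu$ the normal to $C$ at a regular point where $\Delta_Cq\le0$.
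\end{proof}

\section{A shrinking doughnut and the associated minimal cones}

We identify $\R^5$ with the space of symmetric $3\times3$ matrices of trace zero, on which $SO(3)$ acts by conjugation. Let $\cS\subset\R^5$ be the closed cone of matrices with a repeated eigenvalue. These are exactly the points with infinite stabilizer.

The orbit space is a sector $\{|\theta|\le\pi/6\}$ in the plane of diagonal matrices, with polar coordinates $(r,\theta)$. Its boundary corresponds to $\cS$, and the map $\eta\mapsto-\eta$ corresponds to $\theta\mapsto-\theta$. The differences of eigenvalues are multiples of three linear forms $l_i(\eta)=\eta\cdot e_i$ on this plane, with $|e_i|=1$. The volume of an orbit is proportional to $\Pi=l_1l_2l_3$, which is a multiple of the harmonic polynomial $r^3\cos3\theta$. An invariant hypersurface with unit normal $\nu$ has as principal curvatures the curvature $k_0$ of its profile curve and $k_i=\nu\cdot e_i/l_i$ for $i=1,2,3$.

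We call \emph{doughnut} an invariant domain $\Omega=-\Omega\subset\R^5$ whose profile is a smooth disc compactly contained in the open sector. Thus $\overline\Omega\cap\cS=\emptyset$. Its boundary $\Sigma$, with outer normal $\nu$, is a \emph{shrinker} if $H=\frac12\eta\cdot\nu$. This means that $\sqrt\tau\,\Sigma$ moves by mean curvature as $\tau$ decreases. The stability operator of a shrinker is
$$
L=\Delta_\Sigma-\tfrac12\eta\cdot\nabla_\Sigma+|A|^2+\tfrac12 ,
$$
where $A$ is the second fundamental form. Let $\mu$ be its largest eigenvalue, so that $L\varphi=\mu\varphi$ for an invariant function $\varphi>0$.

We write points of $\R^n$ as
$$
x=(x',w,y)\in\R^{n-6}\times\R\times\R^5,
$$
and we let $\cG=O(n-6)\times SO(3)$ act on $x'$ and $y$.

\begin{proposition}\label{cone}
For every large $n$ there is a doughnut $\Omega_n$, with boundary $\Sigma_n$, such that the cone
$$
\cC_n=\{x\in\R^n\setminus\{0\}:\ \sqrt{2n}\,y/|x|\in\Sigma_n\}
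$$
has zero mean curvature. Every sequence $n\to\infty$ has a subsequence along which $\Sigma_n$ converges smoothly to the boundary $\Sigma$ of a doughnut $\Omega$. The limit $\Sigma$ is a shrinker, and it satisfies $\mu>2$.
\end{proposition}

\begin{proof}
{\sc Step 1.} By the reduction of Hsiang and Lawson \cite{HL}, applied to the link of $\cC_n$, the cone is minimal if and only if the profile of $\Sigma_n$ is a geodesic for
\begin{equation}\label{metric}
\Big(1-\frac{r^2}{2n}\Big)^{n-6}\,\Pi^2\,\Big\{\Big(1-\frac{r^2}{2n}\Big)^{-1}dr^2+r^2d\theta^2\Big\}.
\end{equation}
These metrics converge smoothly on compact sets to $e^{-r^2/2}\Pi^2(dr^2+r^2d\theta^2)$, whose geodesics are the profiles of shrinkers. With $\rho=\log r$, the limit is a constant multiple of $e^{-2(v_1(\rho)+v_2(\theta))}(d\rho^2+d\theta^2)$, where
$$
v_1=\tfrac14e^{2\rho}-4\rho,\qquad v_2=-\log\cos3\theta .
$$
The function $v_1$ is convex, with minimum at $\rho_0=\frac12\log8$ and $v_1''(\rho_0)=8$. Denoting by a dot the derivative in Euclidean arclength of the $(\rho,\theta)$ plane, geodesics satisfy
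\begin{equation}\label{geod}
(e^{-v_2}\dot\rho)^{\textstyle\cdot}=-e^{-v_2}v_1'\,\dot\theta^2,\qquad
(e^{-v_1}\dot\theta)^{\textstyle\cdot}=-e^{-v_1}v_2'\,\dot\rho^2 .
\end{equation}

{\sc Step 2.} For $a\ne\rho_0$, consider the geodesic leaving $(a,0)$ in the direction $\partial_\theta$. By the first equation in \eqref{geod}, it moves towards $\{\rho=\rho_0\}$ and, until it gets there, $|\dot\rho|\cos3\theta$ is positive and nondecreasing. Hence it stays away from the sides of the sector and reaches this line transversally, as a graph $\theta=\theta_a(\rho)$. Set
$$
c(a)=\big(\arctan\theta_a'(\rho_0),\ \theta_a(\rho_0)\big).
$$

As $a\to\rho_0$, the quotient $(\rho-\rho_0)/(a-\rho_0)$ converges, as a function of $\theta$, to the solution of
$$
(q'\cos3\theta)'=-8q\cos3\theta,\qquad q(0)=1,\quad q'(0)=0.
$$
While $q>0$, the product $q'\cos3\theta$ is negative and decreasing. Since $1/\cos3\theta$ is not integrable up to $\pi/6$, $q$ has a first zero $\theta_*\in(0,\pi/6)$, which is simple. Therefore $c(a)\to(\mp\pi/2,\theta_*)$ as $a\to\rho_0^\pm$.

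Let $I_-=(b_-,\rho_0)$ and $I_+=(\rho_0,b_+)$ be the maximal intervals of values $a$ for which $\theta_a>0$ on the whole arc except at its starting point. The line $\{\theta=0\}$ is a geodesic, and so the zeros of $\theta_a$ are transversal. Thus, if $b_\pm$ is finite, then $c(b_\pm)=(\alpha_\pm,0)$ with $\pm\alpha_\pm>0$.

We claim that $b_-$ is finite. As $a\to-\infty$, the geodesics converge after translation to the solution of
$$
\dot\theta=\sin\alpha,\qquad\dot\alpha=-4\sin\alpha-3\tan3\theta\cos\alpha,\qquad(\theta,\alpha)(0)=(0,\pi/2).
$$
Along it, the derivative of $\cos3\theta\cos\alpha$ is $4\cos3\theta\sin^2\alpha$, and hence $(\theta,\alpha)\to(0,0)$. This point is a focus, since its characteristic polynomial is $\lambda^2+4\lambda+9$. Thus $\theta$ changes sign, and the claim follows.

Suppose that $b_+=+\infty$. The second equation in \eqref{geod} gives $\dot\theta\le e^{v_1(\rho)-v_1(a)}$, whence
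$$
0\le\theta_a\le\int_{\rho_0}^a\big(e^{2v_1(a)-2v_1(\rho)}-1\big)^{-1/2}d\rho\longrightarrow0\quad\text{as }a\to+\infty.
$$
By continuous dependence for the geodesic equation, the slope at $\rho_0$ also tends to zero. In this case $c(a)\to(\alpha_+,0)$ with $\alpha_+=0$.

In all cases, $c|_{I_+}$ and $c|_{I_-}$ are paths in the open rectangle $(-\pi/2,\pi/2)\times(0,\pi/6)$. The first joins $(-\pi/2,\theta_*)$ to $(\alpha_+,0)$, and the second joins $(\pi/2,\theta_*)$ to $(\alpha_-,0)$. Since $\alpha_-<\alpha_+$, their endpoints interlace on the boundary. Hence the map $(a,b)\mapsto c(a)-c(b)$ has degree $\pm1$ at $0$ on a sufficiently large compact rectangle in $I_+\times I_-$.

For large $n$, the corresponding map for the metric \eqref{metric} is uniformly close to this one, and so it has a zero in the same rectangle. The two arcs then match to first order. Together with their reflections in $\{\theta=0\}$, they form a simple closed geodesic, which defines $\Sigma_n$. The compactness of the rectangle gives the convergence statement.

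{\sc Step 3.} Let $m=\Pi e^{-r^2/4}$, and let $T$ be the unit tangent to the profile of $\Sigma$. Now using arclength in the sector, the geodesic equation is $(mT)'=\nabla m$. The function $\psi=\log\Pi$ satisfies $|\nabla\psi|^2=-\Delta\psi=\sum l_i^{-2}$, because $\Pi$ is harmonic, and $\eta\cdot\nabla\psi=3$. Therefore
$$
\frac{(m\psi')'}m=D^2\psi(T,T)+|\nabla\psi|^2-\frac32
=\sum_{i=1}^3\frac{1-(T\cdot e_i)^2}{l_i^2}-\frac32
=\sum_{i=1}^3k_i^2-\frac32 .
$$
Thus $k_1^2+k_2^2+k_3^2$ has mean value $3/2$ for the Gaussian measure on $\Sigma$. Taking the constant function in the Rayleigh quotient of $L$, we see that $\mu-2$ is at least the mean value of $k_0^2$. This is positive, since the profile is a closed curve.
\end{proof}

From now on $n$ belongs to a sequence along which $\Sigma_n\to\Sigma$. We will prove the theorems for all large $n$ in any such sequence, with a threshold independent of $G$. By Proposition \ref{cone}, this proves them for all large $n$.

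\section{A two-parameter family of almost minimal ends}

In this section and the next one, constants do not depend on $n$ unless we say otherwise.

\subsection{Parabolic variables}
Set
$$
\tau=|x|^2-1,\qquad Y=\sqrt{2n}\,y .
$$
For a function $\psi=\psi(\tau,w,Y)$ we have
\begin{equation}\label{lap}
\frac{\Delta\psi}{2n}=\psi_\tau+\Delta_Y\psi+\frac1n\Big\{2(\tau+1)\psi_{\tau\tau}+2(w\partial_w+Y\cdot\nabla_Y)\psi_\tau+\frac12\psi_{ww}\Big\}.
\end{equation}
On bounded sets of $(\tau,w,Y)$, and for every unit vector $\nu\in\R^n$ with $y$-component $\nu_y$,
\begin{equation}\label{hess}
\frac{\nabla\psi}{\sqrt{2n}}=(0,0,\nabla_Y\psi)+O(n^{-1/2}),\qquad
\frac{D^2\psi(\nu,\nu)}{2n}=D_Y^2\psi(\nu_y,\nu_y)+O(n^{-1/2}).
\end{equation}

For $\tau>0$ we also use the self-similar variables and operators
$$
s=\log\tau,\quad\xi=\frac w{\sqrt\tau},\quad\eta=\frac Y{\sqrt\tau},\qquad
Z=\xi\partial_\xi+\eta\cdot\nabla_\eta,\quad X=\partial_s-\frac Z2 .
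$$
Let $\cA\psi=\frac\tau{2n}\Delta\psi$ and $\cB(\psi,\chi)=\frac\tau{2n}\nabla\psi\cdot\nabla\chi$. Since $X=\tau\partial_\tau$, a computation gives
\begin{align*}
\cA\psi&=X\psi+\Delta_\eta\psi+\frac1n\Big\{2\psi_{ss}-2\psi_s+\frac{\psi_{\xi\xi}}2-\frac{Z^2\psi}2+Z\psi\Big\}+\frac{2e^{-s}}nX(X-1)\psi,\\
\cB(\psi,\chi)&=\nabla_\eta\psi\cdot\nabla_\eta\chi+\frac1n\Big\{2\psi_s\chi_s+\frac{\psi_\xi\chi_\xi}2-\frac{Z\psi\,Z\chi}2\Big\}+\frac{2e^{-s}}nX\psi\,X\chi .
\end{align*}
Where $\nabla\psi\ne0$ we put $\nu=\nabla\psi/|\nabla\psi|$ and
\begin{equation}\label{Q}
\cQ\psi:=\frac\tau{2n}\big\{\Delta\psi-D^2\psi(\nu,\nu)\big\}
=\cA\psi-\frac{e^s\,\cB\big(\psi,e^{-s}\cB(\psi,\psi)\big)}{2\cB(\psi,\psi)} .
\end{equation}
The mean curvature of the boundary of $\{\psi>0\}$ is $-2n\,\cQ\psi/(\tau|\nabla\psi|)$. If we delete the terms with the factor $e^{-s}/n$, we obtain the formulas corresponding to $\tau=|x|^2$, for which $\{\eta\in\Sigma_n\}$ is the cone $\cC_n$.

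Fix $\tau_1\in(0,1)$ with $\sqrt{\tau_1}\,\overline\Omega\subset B_{1/2}$, and let $s_0=\log\tau_1-1$. In $\{s\ge s_0\}$ we have $|\xi|\le\xi_0:=(1+e^{-s_0})^{1/2}$. We regard the expressions above as defined for all $s\ge s_0$ and $|\xi|\le\xi_0$.

Let $d_n$ be the signed distance to $\Sigma_n$, positive in $\Omega_n$. Fix $d_*\in(0,1/10)$ such that, for large $n$ and for the limit $\Sigma$, the signed distance is smooth in $\{|d_n|\le5d_*\}$ and $\{d_n\ge-5d_*\}$ does not meet $\cS$. Let $\Phi_n(\eta)$ be a fixed smooth, odd, nondecreasing function of $d_n$, equal to $d_n$ if $|d_n|\le3d_*$ and to $\pm4d_*$ if $\pm d_n\ge5d_*$. Define $\Phi$ in the same way from $\Sigma$.

Let $h(s,\xi,\zeta)$, with $\zeta\in\Sigma_n$, be small and $SO(3)$-invariant. We extend $h$ to be constant along the normals to $\Sigma_n$, and multiply it by a cut-off function of $d_n$ equal to $1$ for $|d_n|\le d_*$ and to $0$ for $|d_n|\ge2d_*$. The function
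$$
F=\Phi_n+h
$$
satisfies $|F|\le1$ and vanishes exactly where $\eta=\zeta+h\nu(\zeta)$. We denote by $\cM(h)(s,\xi,\zeta)$ the value of $\cQ F$ at this point.

By \eqref{Q}, $\cM(h)$ is a smooth function of $(\xi,\zeta)$, of $e^{-s}/n$, and of the $2$-jet of $h$, with bounds independent of $n$. It vanishes when $e^{-s}/n$ and the jet are set to zero, since $\cC_n$ is minimal. Its Taylor coefficients at that point are polynomials in $\xi$, since the denominator in \eqref{Q} does not depend on $\xi$ there. Let $J_n$ be its linearization in $h$ at the same point. The operator $\cB(\Phi_n,\cdot)$ then involves only $\nabla_\eta$ and $\xi\partial_\xi$. Hence, for $q=q(s,\zeta)$,
\begin{equation}\label{Jn}
J_n(\xi^jq)=\xi^j\Big\{\frac2nq_{ss}+\Big(1-\frac1n\Big)q_s+L_{n,j}q\Big\}+\frac{j(j-1)}{2n}\,\xi^{j-2}q,
\end{equation}
where $L_{n,j}$ is a second order elliptic operator on the profile curve of $\Sigma_n$, with principal part independent of $j$. As $n\to\infty$, the equation $\cM(h)=0$ becomes the rescaled mean curvature flow, and $J_n$ becomes $\partial_s-\frac12\xi\partial_\xi+L$. Thus the coefficients of $L_{n,j}$ converge smoothly to those of $L-j/2$.

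\subsection{Construction of the ends}
In this subsection, a bound written as $O(\cdot)$ also holds for every derivative in $(s,\xi,\zeta)$.

\begin{lemma}\label{linear}
Let $0<\beta'<\beta$. Let $q=O(e^{-\beta s})$ be invariant and polynomial in $\xi$ of degree at most $j_0$. Then $J_nv=q$ has a solution $v=O(e^{-\beta's})$ of the same kind, which depends linearly and continuously on $q$. For fixed $\beta$, $\beta'$, and $j_0$, the bounds are uniform as $n\to\infty$.
\end{lemma}

\begin{proof}
Extend $q$ to all $s\in\R$, with support in $\{s\ge s_0-1\}$, by a linear extension operator. By descending induction on $j$, it suffices to invert the operator in braces in \eqref{Jn} on the spaces $e^{-bs}H^k(\R\times\Sigma_n)$, for one $b\in(\beta',\beta)$ and all $j\le j_0$.

Write $L_{n,j}=a_2\partial^2+a_1\partial+a_0$ on the profile curve. This operator commutes with the reflection $\theta\mapsto-\theta$, and so $\oint a_1/a_2=0$. It is therefore self-adjoint for the weight $a_2^{-1}\exp\int a_1/a_2$, which converges as $n\to\infty$. Let $\mu_i$ be its eigenvalues. We expand $e^{bs}v$ in eigenfunctions and take the Fourier transform in $s$. We must then divide by
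$$
\frac2nz^2+\Big(1-\frac1n\Big)z+\mu_i,\qquad z=-b+\mathrm{i}\omega,\quad\omega\in\R .
$$
The imaginary part is $\omega(1-(1+4b)/n)$, and the real part is $\mu_i-b+(b+2b^2-2\omega^2)/n$. For fixed $n$, the modulus has a positive lower bound for all $b$ outside a discrete set. If $b$ is not an eigenvalue of $L-j/2$ for any $j\le j_0$, the lower bound is uniform for large $n$, since the spectra converge. The inverse commutes with $\partial_s$ and $L_{n,j}$, and hence it is bounded on every $e^{-bs}H^k$.
\end{proof}

For $P=(a_+,a_-)\in[-1,1]^2$, consider the polynomial
$$
p_P(w)=-4(4w^2-1)^2+a_+\big(\tfrac12+w\big)+a_-\big(\tfrac12-w\big).
$$
It satisfies $p_P(\pm\frac12)=a_\pm$ and
\begin{equation}\label{poly}
p_P(w)\le-\tfrac12\quad\text{if }|w|\le\tfrac14,\ \text{ if }|w|\ge\tfrac34,\ \text{ or if }a_\pm=-1\text{ and }\pm w\ge\tfrac14 .
\end{equation}
We transplant $\varphi$ to $\Sigma_n$ by the nearest point projection, and we set $2\sigma=\min(1,\mu-2)>0$.

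\begin{proposition}\label{ends}
Given $\Lambda\ge1$, there is a constant $C_0$ with the following property. If $\delta>0$ is small and $n$ is large depending on $\delta$, there are invariant functions $h_P$, polynomial in $P\in[-1,1]^2$, such that
\begin{equation}\label{unif}
\|h_P\|_{C^3}\le C_0\delta,\quad
\big|h_P-\delta e^{-\mu s}p_P(w)\varphi\big|\le C_0\delta^2,\quad
|\cM(h_P)|\le C_0\delta^2e^{-\Lambda s}
\end{equation}
for $s\ge s_0$. In addition, with constants which may depend on $n$,
\begin{equation}\label{fast}
h_P=O(e^{-\sigma s})\qquad\text{and}\qquad\cM(h_P)=O(e^{-ns}).
\end{equation}
\end{proposition}

\begin{proof}
The function $h^0=\delta e^{-\mu s}p_P(w)\varphi$ is a combination of the functions $\delta\xi^je^{-(\mu-j/2)s}\varphi$ with $j\le4$. Hence $h^0=O(\delta e^{-2\sigma s})$; this is where $\mu>2$ is needed. Moreover, $h^0$ is annihilated by $\partial_s-\frac12\xi\partial_\xi+L$. Thus $\cM(h^0)=O(\delta^2e^{-2\sigma s})$ if $n$ is large depending on $\delta$.

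Let $\beta_k=2\sigma+k\sigma/2$. Suppose that $h^k$ is polynomial in $\xi$ and $P$, and that
$$
h^k-h^0=O(\delta^2e^{-\sigma s}),\qquad\cM(h^k)=O(\delta^2e^{-\beta_ks}).
$$
Replacing $\cM$ by a Taylor polynomial of high order, we find $q$, polynomial in $\xi$ and $P$, with $\cM(h^k)-q=O(\delta^2e^{-\beta_{k+1}s})$. Lemma \ref{linear} gives a solution $v=O(\delta^2e^{-(\beta_k-\sigma/2)s})$ of $J_nv=-q$. Along the segment from $h^k$ to $h^k+v$, the coefficients of the linearization of $\cM$ differ from those of $J_n$ by $O(e^{-\sigma s})$. Hence $h^{k+1}=h^k+v$ satisfies the induction hypothesis with $k+1$.

After a number of steps depending only on $\Lambda$ and $\sigma$, we reach $\beta_k\ge\Lambda+\sigma$, and \eqref{unif} holds. We now fix $n$ and continue until $\beta_k\ge n$. The new corrections are $O(e^{-(\Lambda+\sigma/2)s})$, with constants depending on $n$. We multiply each of them by a cut-off function which vanishes unless $s$ is very large. This preserves \eqref{unif}, with $2C_0$ in place of $C_0$, and gives \eqref{fast}.
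\end{proof}

\subsection{Geometric barriers}

\begin{lemma}\label{barrier}
There is $\Lambda\ge1$ such that the following holds if $\|h\|_{C^3}$ is small and $n$ is large. Let $g=\sum\kappa_ie^{-\lambda_is}$ be a finite sum with $\kappa_i>0$ and $\lambda_i\ge\Lambda$. Consider a point of $\{s\ge s_0\}$ at which $F\pm g=0$ and
\begin{equation}\label{rates}
2(\lambda_i+1)(1+e^{-s})\le3n/4\quad\text{for all }i.
\end{equation}
Then, at this point, $\nabla(F\pm g)\ne0$ and
$$
\pm\cQ(F\pm g)\le-g+\sup|\cM(h)(s,\cdot)| .
$$
\end{lemma}

\begin{proof}
We treat the upper sign; the other one is symmetric. Put $g_1=-g_s\ge\Lambda g$. The chain rule gives, uniformly for $s\ge s_0$,
\begin{equation}\label{Fbounds}
\frac\tau{2n}\big(|\Delta F|+\|D^2F\|\big)\le C,\qquad
\sqrt{\frac\tau{2n}}\,\nabla F=(0,0,\nabla_\eta F)+O(n^{-1/2}),
\end{equation}
where $\|\cdot\|$ is the operator norm. If $|d_n|\le3d_*$, then $|\nabla_\eta F|\ge1/2$, and $\nabla F$ is not radial. Since $g$ is radial, $\nabla(F+g)\neq0$. If $|d_n|>3d_*$, then locally $F+g=\Phi_n(\eta)+g(s)$ with $g_s\ne0$. The gradient is again nonzero, because $s$ and $\eta$ are independent functions on the support of $\nabla\Phi_n$.

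Let $\nu$ be the direction of $\nabla(F+g)$, and let $x^T$ be the component of $x$ orthogonal to $\nu$. For $q=\tau^{-\lambda}$,
$$
\frac\tau{2n}\big\{\Delta q-D^2q(\nu,\nu)\big\}=-\lambda q\Big\{1-\frac1n-\frac{2(\lambda+1)|x^T|^2}{n\tau}\Big\}.
$$
Since $|x^T|^2\le\tau+1$, condition \eqref{rates} shows that $g$ contributes at most $-g_1/5$ to $\cQ(F+g)$.

It remains to bound the contribution of $F$. If $|d_n|>3d_*$, then $g=|F|\ge3d_*$, and this contribution is at most $Cg$ by \eqref{Fbounds}. If $|d_n|\le3d_*$, then $\nu$ differs from $\nabla F/|\nabla F|$ by at most $2|\nabla g|/|\nabla F|\le Cg_1/\sqrt n$. In this region $\cQ F$ is uniformly Lipschitz in $\eta$, and it equals $\cM(h)$ on $\{F=0\}$. Thus $|\cQ F|\le\sup|\cM(h)(s,\cdot)|+C|F|$. In both cases,
$$
\cQ(F+g)\le-\frac{g_1}5+\frac{Cg_1}{\sqrt n}+Cg+\sup|\cM(h)(s,\cdot)| .
$$
We conclude by taking $\Lambda=6(C+1)$ and $n$ large.
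\end{proof}

We fix this $\Lambda$, take $h_P$ from Proposition \ref{ends}, and write $F_P=\Phi_n+h_P$.

\section{Minimal sets with prescribed ends}

We consider minimal sets $E\subset\R^n$ such that, for some $P\in[-1,1]^2$ and some $\kappa>0$,
\begin{equation}\label{asym}
F_P+\kappa\tau^{-n/3}\ge0\ \text{ on }E\cap\{s\ge s_0\},\qquad
F_P-\kappa\tau^{-n/3}\le0\ \text{ on }E'\cap\{s\ge s_0\}.
\end{equation}
The hole of the doughnut closes where $E$ meets the set $\widehat\cS=\{x\in\R^n:y\in\cS\}$. We show that this can only happen in the two disjoint compact sets
$$
T_\pm=\big\{x\in\widehat\cS:\ -\tfrac14\le\tau\le\tau_1,\ \ |Y|\le1,\ \ \tfrac14\le\pm w\le\tfrac34\big\}.
$$
Note that $|x'|^2\ge\frac3{16}-\frac1{2n}>0$ on $T_\pm$.

\begin{proposition}\label{locate}
Let $\delta$ be small and then $n$ large. For every $P\in[-1,1]^2$ and every minimal set $E$ satisfying \eqref{asym}:
\begin{enumerate}
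\item[(a)] $E\cap\widehat\cS\subset T_+\cup T_-$;
\item[(b)] if $a_\pm=-1$, then $E\cap T_\pm=\emptyset$;
\item[(c)] if $a_\pm=1$, then $E\cap T_\pm\ne\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\sc Step 1.} \emph{The region $\tau\ge\tau_1$.} Let
$$
\kappa'=\sup_{E\cap\{s\ge s_0\}}e^{\Lambda s}\big(-F_P-2e^{-\sqrt n(s-s_0)}\big).
$$
The function inside the supremum is negative at $s=s_0$. By \eqref{asym}, its upper limit as $s\to\infty$ is nonpositive, since $n/3>\Lambda$. Hence, if $\kappa'>0$, the supremum is attained at a point with $s>s_0$. Let $g=\kappa'e^{-\Lambda s}+2e^{-\sqrt n(s-s_0)}$. At that point, $F_P+g$ vanishes and has a minimum on $E$. Lemmas \ref{mp} and \ref{barrier}, together with \eqref{unif}, give
$$
0\le\cQ(F_P+g)\le-g+C_0\delta^2e^{-\Lambda s}.
$$
Thus $\kappa'\le C_0\delta^2$. The same argument applies to $E'$. For $\tau\ge\tau_1$ and $n$ large, we obtain $F_P\ge-C\delta^2$ on $E$ and $F_P\le C\delta^2$ on $E'$.

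We now fix $\delta$ small. Then $d_n(\eta)\ge-d_*$ on $E\cap\{\tau\ge\tau_1\}$. This set therefore misses $\widehat\cS$, and $|Y|\le1$ on $E\cap\{\tau=\tau_1\}$. By \eqref{unif} and $\varphi>0$, there is also $c>0$ such that
\begin{equation}\label{initial}
\begin{array}{ll}
d_n(\eta)\ge c\delta&\text{on }E\cap\{\tau=\tau_1,\ p_P(w)\le-1/4\},\\[2pt]
d_n(\eta)\le-c\delta&\text{on }E'\cap\{\tau=\tau_1,\ p_P(w)\ge1/4\}.
\end{array}
\end{equation}

{\sc Step 2.} \emph{A bound for $\tau\le\tau_1$.} For $\psi=|Y|^2-4\tau$ and every unit vector $\nu$ we have
$$
\Delta\psi-D^2\psi(\nu,\nu)\ge16n-8(n-1)>0.
$$
By Lemma \ref{mp}, the maximum of $\psi$ on $E\cap\{\tau\le\tau_1\}$ is attained at $\tau=\tau_1$. Hence $|Y|^2\le1+4(\tau-\tau_1)$ on this set. In particular, $|Y|\le1$ and $\tau\ge-1/4$ there.

{\sc Step 3.} \emph{The limit $n\to\infty$.} Suppose that the proposition fails for a sequence of dimensions $n$, parameters $P_n\to P$, and sets $E_n$. Let $K$ be the set of all limit points of the coordinates $(\tau,w,Y)$ of sequences $x_n\in E_n\cap\{\tau\le\tau_1\}$. Define $K'$ in the same way from $E_n'$. Both sets are closed, and $K$ is compact by Step 2. We denote their slices by $K_{\tau,w}$ and $K'_{\tau,w}$.

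We claim that they obey an avoidance principle for each fixed $w_0$. Let $\tau_a<\tau_b\le\tau_1$ and $v\in\R^5$, and let the pair $(K^*,\chi)$ be one of
$$
\Big(K,\,-\Phi\Big(\frac{Y-v}{\sqrt\tau}\Big)\Big),\qquad
\Big(K',\,\Phi\Big(\frac{Y-v}{\sqrt\tau}\Big)\Big),\qquad(K,\,1),
$$
with $\tau_a>0$ in the first two cases. Then
\begin{equation}\label{avoid}
\chi<0\text{ on }K^*_{\tau_b,w_0}\quad\Longrightarrow\quad\chi\le0\text{ on }K^*_{\tau,w_0}\ \text{ for all }\tau\in(\tau_a,\tau_b].
\end{equation}

To prove this, call a vector $e\in\R^5$ admissible at a point if $e=\pm\nabla_Y\chi/|\nabla_Y\chi|$ when $\nabla_Y\chi\ne0$, and $|e|\le1$ otherwise. For admissible $e$, the quantity $\chi_\tau+\Delta_Y\chi-D_Y^2\chi(e,e)$ is bounded for $\tau\in[\tau_a,\tau_b]$. It is smooth near $\{\chi=0\}$, and it vanishes on this set because $\Sigma$ is a shrinker. Hence it is at least $-C_1\chi$ in $\{\chi>0\}$, for some $C_1>0$.

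Assume that \eqref{avoid} fails at some point, and consider
$$
\psi=e^{C_1\tau}\chi-\frac b{\tau-\tau_a}-B(w-w_0)^2 .
$$
We take $b>0$ so small that $\psi>0$ at that point. The set $K^*\cap\{\chi\ge0,\ \tau_a\le\tau\le\tau_b\}$ is compact. Thus we can take $B$ so large that $\psi<0$ on $K^*\cap\{\tau=\tau_b\}$. Then $\psi$ attains a positive maximum on $K^*\cap\{\tau_a<\tau\le\tau_b\}$, at a point $z$ with $\tau<\tau_b$ and $\chi>0$.

Along a subsequence, $\psi-|(\tau,w,Y)-z|^4$ has local maxima on $E_n$ (or on $E_n'$) whose coordinates tend to $z$. By Lemma \ref{mp}, \eqref{lap}, and \eqref{hess}, we obtain in the limit
$$
\psi_\tau+\Delta_Y\psi-D^2_Y\psi(e,e)\le0\quad\text{at }z
$$
for an admissible $e$. But the left-hand side is at least $b/(\tau-\tau_a)^2>0$. This proves \eqref{avoid}.

{\sc Step 4.} \emph{Conclusion.} Let $v_*=c\delta\sqrt{\tau_1}/2$. Suppose first that $p_P(w_0)\le-1/2$. By \eqref{initial} and the first case of \eqref{avoid},
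$$
K_{\tau,w_0}\subset v+\sqrt\tau\,\overline\Omega\qquad\text{for all }0<\tau\le\tau_1\text{ and }|v|\le v_*.
$$
Taking $v=0$, we see that these slices miss $\cS$. Taking two different vectors $v$, we see that they are empty for small $\tau>0$. By the third case of \eqref{avoid}, they are also empty for all $\tau\le0$. Thus no slice $K_{\tau,w_0}$ meets $\cS$.

Now, if (a) or (b) failed for infinitely many $n$, then Steps 1 and 2 and \eqref{poly} would give points of $E_n\cap\widehat\cS$ with $\tau\le\tau_1$ and $p_{P_n}(w)\le-1/2$. Their limit would contradict what we have just proved.

Finally, suppose that (c) fails for infinitely many $n$, with a fixed sign. Then $p_P(w_0)=1$ for the corresponding $w_0=\pm1/2$. By \eqref{initial} and the second case of \eqref{avoid}, $K'_{\tau,w_0}$ misses $v+\sqrt\tau\,\Omega$ whenever $0<\tau\le\tau_1$ and $|v|\le v_*$. For small $\tau>0$ we can choose $v\in-\sqrt\tau\,\Omega$, and we obtain $(\tau,w_0,0)\notin K'$. The points of $\R^n$ with these coordinates lie in $T_\pm$, and they belong to $E_n$ for all large $n$. This is a contradiction.
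\end{proof}

From now on $\delta$ and $n$ are fixed, and constants may depend on them. The next lemma is the source of the jumps. It says that an invariant minimal set cannot barely touch $T_\pm$.

\begin{lemma}\label{dichotomy}
Given $\kappa>0$, there is $r_0>0$ with the following property. Let $E$ be a $\cG$-invariant minimal set satisfying \eqref{asym} for this $\kappa$ and some $P$. Then, for each sign, either $\dist(E,T_\pm)\ge r_0$ or $E$ contains a ball of radius $r_0$ centered at a point of $T_\pm$.
\end{lemma}

\begin{proof}
We first show that if $E$ meets $T_\pm$, then so does the interior of $E$. Let $x\in\partial E\cap T_\pm$. Since $x'\ne0$, the orbit of $x$ has dimension at least $n-7$. The singular set of $\partial E$ is invariant and has dimension at most $n-8$. Hence $x$ is a regular point.

The inner normal $\nu$ at $x$ is fixed by the stabilizer of $x$ in $SO(3)$, which is infinite. Therefore $x+r\nu\in\widehat\cS$ for all $r$. For small $r>0$ this point is interior to $E$, and it lies in $T_\pm$ by Proposition \ref{locate}(a).

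If the lemma were false, there would be sets $E_k$ as in the statement with $\dist(E_k,T_\pm)<1/k$ and containing no ball of radius $1/k$ centered on $T_\pm$. A subsequence converges to an invariant minimal set $E$ which satisfies \eqref{asym} and meets $T_\pm$. Some closed ball centered on $T_\pm$ then misses $E'$, and hence it misses $E_k'$ for large $k$. This is a contradiction.
\end{proof}

\section{Barriers for the diffusion equation}

For $\kappa\in\R$, let $\Psi_\kappa=F_P+\kappa\tau^{-n/3}$ in $\{s\ge s_0\}$. We omit $P$ from the notation. All estimates in this section are uniform in $P$.

\begin{proposition}\label{ACbarriers}
There are $\kappa_0\ge1$ and $R_0>0$ such that the following holds for all small $\eps$. There exist smooth, bounded, $\cG$-invariant functions $V_*$ and $V_\kappa$ on $\R^n$, for $|\kappa|\ge\kappa_0$, depending continuously on $P$ and $\kappa$ in $C^2_{\rm loc}$, such that:
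\begin{enumerate}
\item[(a)] $\cN(V_\kappa)<0<\cN(V_{-\kappa})$ in $\R^n$ for $\kappa\ge\kappa_0$;
\item[(b)] $V_{-\kappa}<V_*<V_\kappa$ in $\{|x|\ge R_0\}$ for $\kappa\ge\kappa_0$;
\item[(c)] on any given ball $B_r$, the functions $V_\kappa$ and $-V_{-\kappa}$ are radial, nonincreasing, and larger than $1$ if $\kappa$ is large;
\item[(d)] $|V_{\pm\kappa_0}-V_*|+|\nabla(V_{\pm\kappa_0}-V_*)|+|\cN(V_*)|\le C_\eps(1+|x|)^{1-2n/3}$;
\item[(e)] $|V_{\pm\kappa_0}|\le5/4$, and $V_{\pm\kappa_0}\to\sign\Psi_{\pm\kappa_0}$ as $\eps\to0$, locally uniformly on the set of $(P,x)$ where $\Psi_{\pm\kappa_0}\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $R=|x|$ and $g=\kappa\tau^{-n/3}$. We say that a function is a \emph{symbol of order $m$} if its derivatives of each order $i\ge0$ are bounded by $C_iR^{m-i}$. It is of order $m+0$ if it is of every order larger than $m$. All the operations below commute with $\cG$ and are continuous in $P$.

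{\sc Step 1.} \emph{The interfaces.} Let $\Gamma_\kappa=\{\Psi_\kappa=0,\ R>R_1\}$, with $R_1$ large. By \eqref{fast}, $F_P$ differs from the $0$-homogeneous function $\Phi_n(\sqrt{2n}\,y/R)$ by a symbol of order $-2\sigma$. On $\Gamma_\kappa$ we have $|g|=|F_P|\le1$. We also have $c\le R|\nabla\Psi_\kappa|\le C$ there. The lower bound comes from the angular derivatives where $|g|$ is small, and from the radial derivative elsewhere.

Hence, after rescaling by $1/R$, the hypersurfaces $\Gamma_\kappa$ have bounded geometry, uniformly in $\kappa\in\R$. Let $d$ be the signed distance to $\Gamma_\kappa$, with the sign of $\Psi_\kappa$, and let $\pi$ be the nearest point projection. Both are smooth in a tube $\{|d|\le2c_0R,\ R\ge2R_1\}$, with $c_0>0$ small. Where $|g|$ is small, $\Gamma_\kappa$ is within $C|g|$ of $\Gamma_0$ in the rescaled $C^3$ norm.

We take $\kappa_0$ so large that $\Psi_\kappa$ has the sign of $\kappa$ for $R\le4R_1$ and $|\kappa|\ge\kappa_0$. Condition \eqref{rates} holds for $\lambda=n/3$ and $R\ge R_1$. By Lemma \ref{barrier} and \eqref{fast}, and enlarging $\kappa_0$, the mean curvature $H$ satisfies
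\begin{equation}\label{meancurv}
|H|\le CR^{-n}\ \text{ on }\Gamma_0,\qquad c\le RH/g\le C\ \text{ on }\Gamma_\kappa\ \text{ for }|\kappa|\ge\kappa_0.
\end{equation}

For a function $W(p,z)$ of $p=\pi(x)$ and $z=d(x)/\eps$, we have $\cN(W)=-\eps HW_z+\cN_\kappa(W)$, where
\begin{equation}\label{fermi}
\cN_\kappa(W)=\big\{W_{zz}+f(W)\big\}-\eps(H^{\eps z}-H)W_z+\eps^2\Delta^{\eps z}W .
\end{equation}
Here $H^d$ and $\Delta^d$ are the mean curvature and the Laplacian of the parallel hypersurface at distance $d$. In particular, $H^d-H=d|A|^2+O(d^2R^{-3})$.

{\sc Step 2.} \emph{An approximate solution near $\Gamma_0$.} Let $J=\Delta_{\Gamma_0}+|A|^2$. For every symbol $q$ of order $m+0$ on $\Gamma_0$ and every $\iota>0$, there is a symbol $k$ of order $m+2+\iota$, linear in $q$, such that $Jk-q$ has order $-n$.

Indeed, the Jacobi operator of $\cC_n$ can be inverted on symbols with an arbitrarily small loss in the order. This follows as in Lemma \ref{linear}, using the Fourier transform in $\log R$ and the eigenfunctions of the link. Since $\Gamma_0$ is the normal graph over $\cC_n$ of a symbol of order $1-2\sigma$, the difference of the two Jacobi operators gains a factor $R^{-2\sigma}$. Finitely many iterations then give $k$.

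We look for
$$
W(p,z)=u_0(\tilde z)+v(p,\tilde z),\quad\tilde z=z-k(p),\qquad
k=\sum_{j=1}^{n-1}\eps^jk_j,\quad v=\sum_{j=2}^{n+1}\eps^jv_j .
$$
We expand $\cN_0(W)$ in powers of $\eps$, for fixed $(p,\tilde z)$. The coefficients of $\eps^0$ and $\eps^1$ vanish. With $k_0=0$, the coefficient of $\eps^j$ for $2\le j\le n+1$ is
$$
\partial_{\tilde z}^2v_j+f'(u_0)v_j-(Jk_{j-2})\,u_0'+q_j ,
$$
where $q_j$ depends only on the $k_i$ with $i\le j-3$ and the $v_i$ with $i\le j-2$.

We have $q_2=-|A|^2\tilde z\,u_0'$, which is orthogonal to $u_0'$ by \eqref{center}. This determines $v_2$, of order $-2$. For $j\ge3$, we choose $k_{j-2}$ to cancel the component of $q_j$ along $u_0'$ up to order $-n$, and then $v_j$ to cancel the orthogonal component.

Each explicit factor $\eps$ in the expansion of \eqref{fermi} comes with a curvature or a derivative in $p$, and thus with a factor $R^{-1}$. Each term contains a derivative of $u_0$ or one of the $v_i$. By induction, $q_j$, $v_j$, and $k_j$ are symbols of order $-j$ up to an arbitrarily small loss, and $q_j$ and $v_j$ are $O(e^{-\gamma'|\tilde z|})$ with all derivatives, for every $\gamma'<\gamma$. We choose the losses so that their total effect is less than $1/2$. Then
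\begin{equation}\label{kv}
k=O(\eps R^{-1/2}),\qquad v=O(\eps^2R^{-2}e^{-\gamma|\tilde z|/2})
\end{equation}
as symbols in $p$, together with their derivatives in $\tilde z$. Taylor's formula gives
\begin{equation}\label{res0}
|\cN_0(W)|\le C\eps^2R^{-n}\quad\text{in the tube of }\Gamma_0 .
\end{equation}

{\sc Step 3.} \emph{The same profile near $\Gamma_\kappa$.} Using the projection onto $\Gamma_0$ and a cut-off function, we extend $k$ and $v$ to all $p\in\R^n$ with $|p|\ge\frac32R_1$, preserving \eqref{kv}. Thus $W$ is defined near every $\Gamma_\kappa$. We claim that
\begin{equation}\label{resk}
|\cN_\kappa(W)|\le C\eps^2R^{-2}|g|\quad\text{in the tube of }\Gamma_\kappa,\text{ for }|\kappa|\ge\kappa_0.
\end{equation}
By \eqref{kv}, each of the three terms in \eqref{fermi} is $\eps^2R^{-2}$ times a bounded quantity. This proves \eqref{resk} where $|g|$ is bounded below. These quantities are uniformly Lipschitz functions of the point $p$ and of the $3$-jet of the hypersurface at $p$, both measured at scale $R$. Where $|g|$ is small, we may therefore compare with the nearest point of $\Gamma_0$, with an error $C\eps^2R^{-2}|g|$. Since $R^{-n}\le R^{-2}|g|$, \eqref{res0} gives the claim.

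For $\kappa\in\R$ and $R\ge2R_1$, let $\widetilde V_\kappa$ be equal to $W$ where $|d|\le c_0R$ and to $\sign\Psi_\kappa$ outside the tube. In between we interpolate with a cut-off function of $d/R$, which creates errors $O(e^{-cR/\eps})$. With $\langle x\rangle=(1+|x|^2)^{1/2}$ and a small constant $\vartheta>0$, we define
$$
V_\kappa=\widetilde V_\kappa+b_\kappa,\qquad
b_\kappa=\vartheta\eps\,\langle x\rangle^{-1}\arctan\big(\kappa\langle x\rangle^{-2n/3}\big).
$$
For $|\kappa|\ge\kappa_0$, we extend $\widetilde V_\kappa$ to $B_{2R_1}$ by the constant $\sign\kappa$. We put $R_0=3R_1$, and we let $V_*$ be $V_0$ times a radial cut-off function which vanishes near $\overline{B_{2R_1}}$ and equals $1$ for $R\ge R_0$. Properties (c) and (e) are then clear, since $\Gamma_\kappa$ leaves every compact set as $|\kappa|\to\infty$.

{\sc Step 4.} \emph{Proof of} (a). Let $\kappa\ge\kappa_0$; the other case is symmetric. We have $|\Delta b_\kappa|\le Cb_\kappa$ in $\R^n$, and $b_\kappa$ is comparable to $\vartheta\eps g/R$ in the tube. By \eqref{meancurv}, \eqref{kv}, and \eqref{resk}, in the tube
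$$
\cN(V_\kappa)\le-c\,\frac{\eps g}R\,u_0'(\tilde z)+C\frac{\eps^2g}{R^2}+C\eps^2b_\kappa+f(\widetilde V_\kappa+b_\kappa)-f(\widetilde V_\kappa).
$$
Since $f'(\pm1)<0$, there is $z_0$ such that the last difference is at most $-cb_\kappa$ where $|\tilde z|\ge z_0$. Where $|\tilde z|\le z_0$ it is at most $Cb_\kappa$, and we fix $\vartheta$ so small that this is absorbed by half of the first term. In both regions $\cN(V_\kappa)<0$ for small $\eps$. Outside the tube, $\cN(V_\kappa)\le(C\eps^2-c)b_\kappa<0$.

{\sc Step 5.} \emph{Proof of} (b) \emph{and} (d). As $\kappa\in\R$ varies, $\Gamma_\kappa$ moves with normal speed $\tau^{-n/3}/|\nabla\Psi_\kappa|$. Thus, in the tube, $\partial_\kappa d$ is positive and comparable to $R^{1-2n/3}$, and $|\partial_\kappa\pi|\le CR^{1-2n/3}$. We have
\begin{equation}\label{dkappa}
\partial_\kappa\big[W(\pi,d/\eps)\big]=(u_0'+v_{\tilde z})\big(\eps^{-1}\partial_\kappa d-\nabla k\cdot\partial_\kappa\pi\big)+\nabla_pv\cdot\partial_\kappa\pi .
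\end{equation}
By \eqref{kv}, $u_0'+v_{\tilde z}$ is positive on an interval of values of $\tilde z$ which exhausts $\R$ as $\eps\to0$. Hence $u_0'+v_{\tilde z}\ge-o(1)\eps^2R^{-2}$ everywhere. It follows that, in the tube,
$$
\partial_\kappa\widetilde V_\kappa\ge-o(1)\,\eps R^{-1-2n/3},\qquad\text{while}\qquad\partial_\kappa b_\kappa\ge c\,\vartheta\eps R^{-1-2n/3}.
$$
Outside the tube, $\partial_\kappa V_\kappa=\partial_\kappa b_\kappa>0$. Thus, for small $\eps$, $V_\kappa$ is strictly increasing in $\kappa\in\R$ on $\{R\ge R_0\}$, which gives (b).

Formula \eqref{dkappa} and its gradient also give $|\partial_\kappa V_\kappa|+|\nabla\partial_\kappa V_\kappa|\le C_\eps R^{1-2n/3}$. Integrating from $0$ to $\pm\kappa_0$, we bound the first two terms in (d). The bound on $\cN(V_*)$ follows from \eqref{meancurv} and \eqref{res0}.
\end{proof}

\section{Construction of the monotone solutions}

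\subsection{The renormalized energy}
For $u=V_*+\phi$ with $\phi\in H^1(\R^n)$, let
$$
\cE_P(u)=\int_{\R^n}\Big\{\frac{\eps^2}2|\nabla\phi|^2+G(V_*+\phi)-G(V_*)-G'(V_*)\phi-\cN(V_*)\phi\Big\}dx .
$$
The right-hand side of Proposition \ref{ACbarriers}(d) belongs to $L^2(\R^n)$, since $n>6$. Hence $\cE_P$ is well defined, and all its terms except the first one are continuous in $(P,\phi)\in[-1,1]^2\times L^2$. A compactly supported perturbation changes $\cE_P$ and the usual energy by the same amount. Moreover,
\begin{equation}\label{lattice}
\cE_P(\min(u,v))+\cE_P(\max(u,v))=\cE_P(u)+\cE_P(v).
\end{equation}
We set
$$
\cK_P=\{u\in V_*+H^1(\R^n):\ V_{-\kappa_0}\le u\le V_{\kappa_0}\},\qquad m(P)=\inf_{V_*+H^1}\cE_P .
$$
We call $\cE_P(u)-m(P)$ the \emph{excess} of $u$.

\begin{lemma}\label{trap}
The set $\cK_P$ is nonempty, and $m(P)=\inf_{\cK_P}\cE_P$.
\end{lemma}

\begin{proof}
For $r\ge R_0$, let $u_r$ minimize $\cE_P$ among the functions equal to $V_*$ outside $B_r$. By density, $\cE_P(u_r)\to m(P)$ as $r\to\infty$. It suffices to show that $u_r\in\cK_P$.

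The maximum principle gives $u_r\le\max(1,\max_{\partial B_r}V_*)$ in $B_r$. By (b) and (c) of Proposition \ref{ACbarriers}, $u_r<V_\kappa$ in $\overline{B_r}$ for large $\kappa$. We now decrease $\kappa$ down to $\kappa_0$. A first contact point cannot lie on $\partial B_r$, by (b), nor in $B_r$, by (a). Thus $u_r<V_{\kappa_0}$, and in the same way $u_r>V_{-\kappa_0}$.
\end{proof}

We record two consequences of Proposition \ref{ACbarriers}(d). Convergence of functions in $\cK_P$ always refers to $\phi=u-V_*$. Let $P_k\to P$.
\begin{enumerate}
\item[(i)] If $u_k\in\cK_{P_k}$ and $\cE_{P_k}(u_k)$ is bounded above, a subsequence converges in $L^2$ to some $u\in\cK_P$ with $\cE_P(u)\le\liminf\cE_{P_k}(u_k)$. If the energies converge to $\cE_P(u)$, the convergence holds in $H^1$.
\item[(ii)] Every $u\in\cK_P$ is the $H^1$ limit of a sequence $u_k\in\cK_{P_k}$.
\end{enumerate}
For (i), we use Rellich's theorem and that the functions $\phi_k$ are dominated by a fixed $L^2$ function. For (ii), we truncate $\phi$ by the two functions $V_{\pm\kappa_0}-V_*$, which depend continuously on $P$ in $H^1$. In particular, $m(P)$ is attained in $\cK_P$ and is a continuous function of $P$.

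Let $r_0$ be given by Lemma \ref{dichotomy} with $\kappa=\kappa_0$. We define
$$
\ell_\pm(u)=\max_{x\in T_\pm}\ \frac1{|B_{r_0}|}\int_{B_{r_0}(x)}u .
$$
These functionals are nondecreasing in $u$, and continuous under $L^1_{\rm loc}$ convergence.

\begin{lemma}\label{labels}
If $\eps$ is small, there is $e_*>0$ with the following property. For every $P$ and every $u\in\cK_P$ with excess at most $e_*$, and for each sign, we have $|\ell_\pm(u)|>3/4$. Moreover, $\ell_\pm(u)$ has the sign of $a_\pm$ whenever $|a_\pm|=1$.
\end{lemma}

\begin{proof}
For fixed $\eps$, by (i) and the continuity of $m$, it is enough to treat functions of excess zero. These are global minimizers for \eqref{eqeps}.

Any two of them are ordered. Indeed, by \eqref{lattice} their minimum has excess zero. It is thus a solution, and it equals one of them by the strong maximum principle. We apply this to $u$ and its image under an element of $\cG$. As both have the same integral on each ball $B_r$, they coincide. Hence $u$ is $\cG$-invariant.

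Now let $\eps_k\to0$ and $P_k\to P$, and let $u_k\in\cK_{P_k}$ have excess zero. By Theorem \ref{modica}, a subsequence converges to $\mathbf 1_E-\mathbf 1_{\R^n\setminus E}$ for an invariant minimal set $E$. By Proposition \ref{ACbarriers}(e), $E$ satisfies \eqref{asym} with $\kappa=\kappa_0$. Lemma \ref{dichotomy} shows that $\ell_\pm(u_k)\to1$ if $E$ meets $T_\pm$, and $\ell_\pm(u_k)\to-1$ otherwise. We conclude by Proposition \ref{locate}(b) and (c).
\end{proof}

We fix such $\eps$ and $e_*$.

\subsection{Two adjacent solutions with the same energy}

\begin{proposition}\label{gap}
For every $e\in[0,e_*/2)$ there exist $P\in[-1,1]^2$ and two solutions $\usub<\usup$ of \eqref{eqeps} in $\cK_P$, both with excess $e$, such that every other function $u\in\cK_P$ with $\usub\le u\le\usup$ has excess larger than $e$.
\end{proposition}

\begin{proof}
We say that $u\in\cK_P$ is of \emph{type $0$} if $\ell_-(u)<0$ and $\ell_+(u)<0$, and of \emph{type $1$} if $\ell_-(u)<0$ and $\ell_+(u)>0$. For $j=0,1$, let $e_j(P)$ be the smaller of $e_*$ and the infimum of the excess among functions of type $j$.

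Each type is an open condition, and so $e_j$ is upper semicontinuous by (ii). By Lemma \ref{labels}, each type is also a closed condition among functions with excess at most $e_*$. Hence, by (i), $e_j$ is lower semicontinuous, and the infimum is attained if $e_j(P)<e_*$.

On the four sides of the square, Lemma \ref{labels} gives
$$
\begin{array}{ll}
e_1=e_*\ \text{ if }a_+=-1,&\qquad e_0=e_*\ \text{ if }a_+=1,\\[2pt]
\min(e_0,e_1)=0\ \text{ if }a_-=-1,&\qquad e_0=e_1=e_*\ \text{ if }a_-=1 .
\end{array}
$$
Thus the Poincar\'e-Miranda theorem applies to the continuous map
$$
P\longmapsto\big(e_0-e_1,\ \min(e_0,e_1)-e\big).
$$
It provides a point $P$ with $e_0(P)=e_1(P)=e$.

For this $P$, every $u\in\cK_P$ with $\ell_-(u)<0$ has excess at least $e$. Let $\mathcal Z$ be the set of those with excess exactly $e$. It is the union of two nonempty compact sets, formed by its elements of type $0$ and of type $1$. Each element of $\mathcal Z$ is a local minimizer of $\cE_P$ in the convex set $\cK_P$. Hence it solves \eqref{eqeps}, by Lemma \ref{obstacle}.

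We claim that $\mathcal Z$ is totally ordered. Let $u,v\in\mathcal Z$. Clearly $\ell_-(\min(u,v))<0$. Since $u,v\ge-5/4$, we have $\max(u,v)\le u+v+5/4$, and therefore
$$
\ell_-(\max(u,v))<-\tfrac34-\tfrac34+\tfrac54<0 .
$$
Thus both the minimum and the maximum have excess at least $e$. By \eqref{lattice}, both belong to $\mathcal Z$. The strong maximum principle then gives $u<v$, $u\equiv v$, or $u>v$.

Let $\usub$ be the largest element of type $0$ in $\mathcal Z$, and $\usup$ the smallest element of type $1$. Since $\ell_+$ is nondecreasing, $\usub<\usup$. Any $u\in\cK_P$ between them has $\ell_-(u)<0$. If its excess is at most $e$, then it lies in $\mathcal Z$, and so it equals $\usub$ or $\usup$.
\end{proof}

\subsection{The connecting solution}
Let $P$, $\usub$, and $\usup$ be as in Proposition \ref{gap}. We call \emph{path} a function $U(x,t)$ with $\usub\le U\le\usup$ such that $U-\usub\in H^1(\R^n\times I)$ for every bounded interval $I$, and such that $U(\cdot,t)$ converges in $L^2$ to $\usub$ as $t\to-\infty$ and to $\usup$ as $t\to+\infty$. Its action is
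$$
\cI(U)=\int_\R\Big\{\frac{\eps^2}2\|\partial_tU(\cdot,t)\|_{L^2}^2+\cE_P(U(\cdot,t))-\cE_P(\usub)\Big\}dt .
$$
The integrand is nonnegative by Proposition \ref{gap}.

\begin{proposition}\label{hetero}
The action attains its minimum at a path $U$ which solves \eqref{eqeps} in $\R^{n+1}$ and satisfies $\partial_tU>0$.
\end{proposition}

\begin{proof}
For $T\ge1$, let $U_T$ minimize $\cI$ among the paths equal to $\usub$ for $t\le-T$ and to $\usup$ for $t\ge T$. It exists by the direct method, since $\usup-\usub\in H^1$. By Lemma \ref{obstacle}, any such minimizer is a solution in $\{|t|<T\}$.

We have $\cI(U_T)\to\inf\cI$ as $T\to\infty$. Indeed, along any path of finite action there are times tending to $\pm\infty$ at which the energy tends to $\cE_P(\usub)$. By (i), the corresponding slices converge in $H^1$ to $\usup$ and $\usub$. They can thus be joined to these limits linearly, in unit time, with action tending to zero.

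Next, $U_T$ is nondecreasing in $t$. To see this, let $a>0$ and $U_T^a=U_T(\cdot,\cdot+a)$. Then $\min(U_T,U_T^a)$ is a competitor for the interval $[-T,T]$, and $\max(U_T,U^a_T)$ is one for $[-T-a,T-a]$. Their actions add up to $2\cI(U_T)$, and hence both are minimizers. The first one is thus a solution in $\{|t|<T\}$. It lies below $U_T$ and agrees with it for $t>T-a$. By the strong maximum principle it equals $U_T$, that is, $U_T\le U_T^a$.

We translate $U_T$ in $t$ so that
\begin{equation}\label{normal}
\|U_T(\cdot,0)-\usub\|_{L^2}=\tfrac12\|\usup-\usub\|_{L^2}.
\end{equation}
The functions $U_T-\usub$ are bounded in $H^1(\R^n\times I)$ for bounded $I$, and they are dominated by $\usup-\usub$. They are also equicontinuous as maps from $\R$ to $L^2$. Hence a subsequence of $U_T$ converges in $L^2$, locally uniformly in $t$, to a function $U$. This function is nondecreasing in $t$, satisfies \eqref{normal}, and has $\cI(U)\le\inf\cI$.

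Since the action is finite, (i) shows that the limits of $U$ as $t\to\pm\infty$ have energy at most $\cE_P(\usub)$. By Proposition \ref{gap}, they belong to $\{\usub,\usup\}$. By \eqref{normal}, the lower one is $\usub$ and the upper one is $\usup$. Thus $U$ is a path of least action, and it is a solution by Lemma \ref{obstacle}. Finally, $\partial_tU$ is a nonnegative and nontrivial solution of the linearized equation, and so it is positive.
\end{proof}

The functions $\usub$ and $\usup$ lie between $V_{-\kappa_0}$ and $V_{\kappa_0}$. Along rays from the origin not contained in $\cC_n$, both barriers tend to $1$ on one side of the cone and to $-1$ on the other. Hence $\usub$ and $\usup$ are nonconstant, and $-1<\usub<U<\usup<1$. By construction, $\usup-\usub\in H^1(\R^n)$ and $\partial_tU\in L^2(\R^{n+1})$.

\begin{proof}[Proof of Theorem \ref{main}]
We take $e=e_*/4$ in Proposition \ref{gap}, and we let $U$ be the monotone solution of Proposition \ref{hetero}. Since $\usup$ has excess $e>0$, by density there is $\phi\in C_c^\infty(\R^n)$ with
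$$
\cE_P(\usup+\phi)\le\cE_P(\usup)-e/2 .
$$
Let $0\le\chi\le1$ be a smooth function equal to $1$ on $[-T,T]$, supported in $[-T-1,T+1]$, and with $|\chi'|\le2$. We perturb $U$ by $\phi(x)\chi(t-a)$. As $a\to+\infty$, $U(\cdot,\cdot+a)$ converges to $\usup$ in $C^1_{\rm loc}$. Thus the change of energy converges to a number not larger than $-eT+C$, with $C$ independent of $T$. It is negative if we choose $T$ large and then $a$ large. Hence $U$ is not a global minimizer, and $U(\eps x,\eps t)$ is the desired solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
We now take $e=0$. It only remains to show that the solution $U$ of Proposition \ref{hetero} is a global minimizer. Both $\usub$ and $\usup$ minimize $\cE_P$ in all of $V_*+H^1$. By \eqref{lattice}, neither of the operations $v\mapsto\min(v,\usup)$ and $v\mapsto\max(v,\usub)$ increases $\cE_P$.

Let $\widetilde U$ be a compactly supported perturbation of $U$. We apply both operations to each slice of $\widetilde U$. This does not increase $|\partial_t\widetilde U|$, and it produces a path. Hence $\cI(\widetilde U)\ge\cI(U)$. Since $\cI(\widetilde U)-\cI(U)$ is the change in the usual energy, $U$ is a global minimizer. We conclude by rescaling.
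\end{proof}

\begin{remark}
{\rm The solutions of Theorems \ref{main} and \ref{second} have the same blow-down, namely the function equal to $\pm1$ on the two sides of $\cC_n\times\R$. Thus the minimality of a monotone solution cannot be decided from its blow-down.}
\end{remark}

\end{document}
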